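\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{que}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathcal C_\beta}
\newcommand{\W}{\mathcal W_\beta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[On a Helson--Szeg\H{o} theorem]
{On a Helson--Szeg\H{o} theorem for Banach function spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
H.~Helson and G.~Szeg\H{o} \cite{HS} described the weights for which the Hilbert transform $H$ is bounded on $L^2(w)$. We prove their theorem, with the same critical angle, for all Banach function spaces. The entropy function of a space $X$ determines an angle $\alpha(X)$, and $H$ is bounded on $X$ if and only if $\alpha(X)<\pi/2$. In this case the infimum of the norm of $H$ over all equivalent lattice norms is exactly $\tan(\pi/4+\alpha(X)/2)$.
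\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex Banach function space (BFS) over $\R^n$, with associate space $X'$. Call a bounded measurable set $A$ \emph{good} if $\chi_A\in X\cap X'$. A \emph{density} is a function $a\ge0$ with $\int a=1$, and a \emph{test density} is a bounded density vanishing off a good set. For such $a$ put
$$
\Phi_X(a)=\sup_{\|f\|_X\le1}\int a\log|f|,\qquad E_X(a)=\Phi_X(a)-\Phi_{X'}(a).
$$
The function $\Phi_X$ is known as the entropy, or indicator, of $X$ \cite{Gi,K}.

For $n=1$, consider the Hilbert transform and the Riesz projection
$$
Hf(x)=\frac1\pi\,\text{p.v.}\int_\R\frac{f(y)}{x-y}\,dy,\qquad P=\frac12(I+iH).
$$
Boundedness of $H$ on $X$ is understood to include the requirement that $f/(1+|x|)\in L^1$ for all $f\in X$.

Helson and Szeg\H{o} \cite{HS} proved that $H$ is bounded on $L^2(w)$ exactly when $\log w=u+\tilde v$ with $u\in L^\infty$ and $\|v\|_\infty<\pi/2$. Here $u,v$ are real and $\tilde v$ is the conjugate function. Cotlar and Sadosky \cite{CS} found a version for $L^p(w)$.

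For general $X$, Rutsky \cite{Ru} showed that $H$ is bounded on $X$ if and only if the Hardy--Littlewood maximal operator $M$ is bounded on both $X$ and $X'$ (see also \cite{N}). The condition on $X'$ was shown to be redundant for variable Lebesgue spaces by Diening \cite{D}, for a class of weighted variable Lebesgue spaces by Lerner \cite{L1}, and recently for all $s$-concave spaces, $1<s<\infty$, again by Lerner \cite{L2}. These theorems reduce one operator to another, and there remains the problem of recognizing the spaces from their norms. The natural Muckenhoupt conditions do not solve it. Gon\c{c}alves, Oikari and Roberts \cite{GOR} showed that even the strong Muckenhoupt condition is insufficient for weighted variable Lebesgue spaces, and they characterized these particular spaces by means of auxiliary $A_1$ weights.

In this paper we show that the Helson--Szeg\H{o} condition has a form valid in every BFS. Given $X$ over $\R$, let the \emph{angle} $\alpha(X)\in[0,\infty]$ be the infimum of those $\beta\ge0$ for which there is $C<\infty$ such that
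\begin{equation}\label{cond}
|E_X(a)-E_X(b)|\le\beta\,\|H(a-b)\|_{L^1}+C
\end{equation}
for all test densities $a,b$. Note that $\alpha(X')=\alpha(X)$, since $E_{X'}=-E_X$.

\begin{theorem}\label{main}
Let $X$ be an arbitrary BFS over $\R$. Then $H$ is bounded on $X$ if and only if $\alpha(X)<\pi/2$. In this case
\begin{equation}\label{norms}
\inf\|H\|=\tan\Big(\frac\pi4+\frac{\alpha(X)}2\Big),\qquad \inf\|P\|=\frac1{\cos\alpha(X)},
\end{equation}
where the infima are taken over all equivalent lattice norms on $X$.
\end{theorem}

No convexity, concavity, separability or symmetry of $X$ is assumed. If $X=L^2(w)$, then $E_X(a)=-\int a\log w$, and the Hahn--Banach theorem turns (\ref{cond}) into the Helson--Szeg\H{o} condition. If $X=L^p$, then $\alpha(X)=\pi|1/p-1/2|$, and the numbers in (\ref{norms}) are the constants of Pichorides \cite{P} and Hollenbeck--Verbitsky \cite{HV}; see Section~6.1.

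Consider next a measurable exponent with $1<p_-\le p(x)\le p_+<\infty$, a weight $0<w<\infty$, and the space $L^{p(\cdot)}_w$ whose unit ball is given by $\int|fw|^{p(x)}dx\le1$. Set
$$
E_{p,w}(a)=\int a\Big(\Big(\frac2{p(x)}-1\Big)\log a-2\log w\Big)dx.
$$

\begin{cor}\label{var}
The following are equivalent:
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $M$ is bounded on $L^{p(\cdot)}_w(\R)$;
\item $H$ is bounded on $L^{p(\cdot)}_w(\R)$;
\item there are $\beta<\pi/2$ and $C$ such that
$$|E_{p,w}(a)-E_{p,w}(b)|\le\beta\|H(a-b)\|_{L^1}+C$$
for all bounded densities $a,b$ vanishing off a bounded set on which $\log w$ is bounded.
\end{enumerate}
\end{cor}

The expression $E_{p,w}$ is linear in the pair $(1/p-1/2,\log w)$. Thus the admissible pairs are those lying in an open ball of a seminorm, and passing to the associate space is the reflection in its center. In Section~6 we obtain exact ranges of self-improvement from this. In Section~3 we give an entropy criterion for $M$ itself, which holds in every BFS and in every dimension.

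The closest earlier result is due to Kalton \cite{K}. For an interpolation scale passing through $L^2$, he showed that an estimate for the entropy on $H^1$ governs the boundedness of $P$ on the spaces sufficiently near $L^2$. The idea of placing each pair $f\in X$, $g\in X'$ into dual weighted $L^2$ spaces goes back to Rubio de Francia \cite{R}. What is new in Theorem~\ref{main} is the exact threshold, which makes the criterion apply to each individual space, and the formulas (\ref{norms}). Both implications are deduced from a single extremal problem for analytic functions with values in a sector.

\section{Preliminaries}

\subsection{Banach function spaces}
A BFS over $\R^n$ or over the unit circle $\T$ is a normed space $X$ of complex measurable functions such that:
\begin{itemize}
\item if $|g|\le|f|$ and $f\in X$, then $g\in X$ and $\|g\|_X\le\|f\|_X$;
\item if $0\le f_j\uparrow f$ and $\sup_j\|f_j\|_X<\infty$, then $f\in X$ and $\|f_j\|_X\uparrow\|f\|_X$ (the Fatou property);
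\item every set of positive measure has a subset $A$ of positive measure with $\chi_A\in X$.
\end{itemize}
Any norm with the first property is called a lattice norm. The associate space is normed by $\|g\|_{X'}=\sup\{\int|fg|:\|f\|_X\le1\}$.

We use the following standard facts (see \cite{LN}). The space $X'$ is a BFS, and $X''=X$ isometrically. There is an \emph{exhaustion}, that is, an increasing sequence of good sets $A_N$ covering almost every point. Taking intersections, we see that two spaces always have a common exhaustion. We also use Lozanovski\u{\i}'s theorem \cite{Lo,Gi}: every density can be written as $fg$ with $f,g\ge0$ and $\|f\|_X=\|g\|_{X'}=1$.

By a \emph{test pair} we mean nonzero bounded functions $f,g\ge0$ which vanish off a good set and satisfy $\|f\|_X\le1$, $\|g\|_{X'}\le1$.

On $\T$ we use normalized Lebesgue measure. There the angle is defined by (\ref{cond}) with $\tilde a-\tilde b$ in place of $H(a-b)$.

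\subsection{The entropy function}
Let $A$ be a good set and $1<r<\infty$. Then $\Phi_X(a)$ is finite for every density $a\in L^r(A)$. Indeed, $\chi_A\in X$ gives a lower bound, while $\chi_A\in X'$ and $a\log^+|f|\le a^r+c_r|f|\chi_A$ give an upper bound.

\begin{lemma}\label{ent}
For all densities $a,b\in L^r(A)$,
\begin{equation}\label{loz}
\Phi_X(a)+\Phi_{X'}(a)=\int a\log a
\end{equation}
and
\begin{equation}\label{diff}
E_X(a)-E_X(b)=\sup_{f,g}\Big(\int a\log\frac{f^2}a+\int b\log\frac{g^2}b\Big),
\end{equation}
where the supremum is over all test pairs.

Suppose further that $X$ is over $\R$ or $\T$, and that (\ref{cond}) holds for the bounded densities supported in the sets of one exhaustion. Then it holds, with the same constants, for all densities $a,b\in L^r(A)$.
\end{lemma}

\begin{proof}
For $f,g$ in the unit balls of $X,X'$, Jensen's inequality gives $\int a\log(|fg|/a)\le\log\int|fg|\le0$. Lozanovski\u{\i}'s factorization gives equality, and (\ref{loz}) follows. Replacing $f$ by
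$$
(1-\varepsilon)\min(|f|,1/\varepsilon)\chi_A+\varepsilon\chi_A/\|\chi_A\|_X
$$
and letting $\varepsilon\to0$, we see that $\Phi_X(a)$ can be computed using only functions supported in $A$ whose logarithm is bounded on $A$. The same is true for $X'$. Together with (\ref{loz}), this yields (\ref{diff}).

It also shows that $\Phi_X$ and $\Phi_{X'}$ are lower semicontinuous on the densities in $L^r(A)$. Their sum is continuous by (\ref{loz}), so each of them is continuous. Let $a_N$ be the density proportional to $\min(a,N)\chi_{A_N}$. Then $a_N\to a$ in $L^r(A)$. Since $a_N-a$ has mean zero and $A$ is bounded, M.~Riesz's theorem and the usual tail estimate give $\|H(a_N-a)\|_{L^1}\to0$, and similarly on $\T$. Approximating $b$ in the same way, we obtain the last assertion.
\end{proof}

\subsection{Weighted variable $L^p$ spaces}
Let $X=L^{p(\cdot)}_w$. The sets $A_N=\{|x|\le N,\ |\log w|\le N\}$ form an exhaustion. For a bounded density $a$ supported in one of them,
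\begin{equation}\label{varent}
0\le\Phi_X(a)-\int a\Big(\frac{\log a}{p(x)}-\log w\Big)dx\le1.
\end{equation}
The left-hand inequality follows by taking $f=a^{1/p}/w$. For the other one, note that $\|f\|_X\le1$ implies
$$
\int\frac a{p(x)}\log\frac{|fw|^{p(x)}}a\,dx\le\int|fw|^{p(x)}dx\le1.
$$
By (\ref{loz}) and (\ref{varent}), $|E_X-E_{p,w}|\le2$. Hence the equivalence of (ii) and (iii) in Corollary~\ref{var} follows from Theorem~\ref{main} and Lemma~\ref{ent}. The equivalence of (i) and (ii) follows from the results of \cite{Ru,L2} quoted in the introduction, since $X$ is $p_+$-concave.

\subsection{Passing to the circle}
On $\T$, let $P$ be the projection onto the nonnegative frequencies, and let $S=2P-I$. Put $z=\frac{x-i}{x+i}$ and $Uf(z)=\sqrt\pi\,(x+i)f(x)$. Then $U$ is unitary from $L^2(\R)$ onto $L^2(\T)$ and maps one Hardy space onto the other. Hence $U(iH)=SU$, and this identity extends to $L^1(dx/(1+|x|))=U^{-1}L^1(\T)$.

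If $X$ is a BFS over $\R$, then $Y=UX$ is a BFS over $\T$, and $Y'=UX'$. A test density $a$ corresponds to the density $a^\circ(z)=\pi(1+x^2)a(x)$. Both entropies change by $\int a\log(\sqrt\pi|x+i|)$, so $E_Y(a^\circ)=E_X(a)$. Multiplication by the positive function $\pi(1+x^2)$ maps $H^1$ of the upper half-plane isometrically onto $\{F\in H^1(\T):F(0)=0\}$. Therefore
$$
\|H(a-b)\|_{L^1(\R)}=\|\widetilde{a^\circ}-\widetilde{b^\circ}\|_{L^1(\T)}.
$$
By Lemma~\ref{ent}, $\alpha(Y)=\alpha(X)$. So it is enough to prove Theorem~\ref{main} on $\T$, with $S$ in place of $H$. Boundedness of $S$ on $X$ includes the requirement $X\subset L^1(\T)$.

\subsection{Analytic functions with values in a sector}
For the facts on Hardy spaces used below see \cite{Ga}. Fix $0<\beta<\pi/2$ and $1<r<\pi/(2\beta)$, and write
$$
s=\sin\beta,\qquad K_\beta=\tan\Big(\frac\pi4+\frac\beta2\Big)=\sqrt{\frac{1+s}{1-s}}.
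$$
Let $\CC$ be the convex cone of analytic functions $h$ in the disc such that $\re h>0$ and $|\arg h|\le\beta$. These are exactly the functions with boundary values
\begin{equation}\label{param}
h=\exp(\lambda+\tilde v-iv),\qquad \lambda\in\R,\quad -\beta\le v\le\beta.
\end{equation}
Since $\re h^{\pm r}\ge|h|^{\pm r}\cos(r\beta)$, the mean value property gives $h^{\pm1}\in H^r$ and
\begin{equation}\label{zyg}
\|h^{\pm1}\|_{L^r}\le c\,|h(0)|^{\pm1}.
\end{equation}
Also, $\log\re h=\lambda+\tilde v+\log\cos v$. Hence, for densities $a,b\in L^r$,
\begin{equation}\label{pair}
\Big|\int(b-a)\log\re h-\int(\tilde a-\tilde b)v\Big|\le\log\frac1{\cos\beta}.
\end{equation}

Let $\W$ be the class of weights $u$ such that $u,1/u\in L^1(\T)$,
$$
\|S\|_{L^2(u)}\le K_\beta\quad\text{and}\quad\|P\|_{L^2(u)}\le1/\cos\beta.
$$
This class is closed under sums and positive multiples. It is also closed under $u\mapsto1/u$, because $S$ and $P$ are self-adjoint. The next lemma is the classical argument of \cite{HS}.

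\begin{lemma}\label{hs}
If $h\in\CC$, then $|h|\in\W$.
\end{lemma}

\begin{proof}
Put $u=|h|$. Then $|u-h\cos\beta|\le su$. Let $\psi$ be a trigonometric polynomial, $\psi_+=P\psi$ and $\psi_-=\psi-\psi_+$. Since $\int\psi_+\overline{\psi_-}\,h=0$, we have $|\langle\psi_+,\psi_-\rangle|\le s\|\psi_+\|\|\psi_-\|$ in $L^2(u)$. It follows that
$$
\frac{\|S\psi\|^2}{1+s}\le\|\psi_+\|^2+\|\psi_-\|^2\le\frac{\|\psi\|^2}{1-s},\qquad(1-s^2)\|\psi_+\|^2\le\|\psi\|^2.
$$
These estimates extend to $L^2(u)\subset L^1$ by density.
\end{proof}

For $f,g\ge0$ and $h\in\CC$, set
$$
J_{f,g}(h)=\int\Big(f^2\re h+\frac{g^2}{\re h}\Big).
$$

\begin{lemma}\label{comp}
If $f,g$ are bounded and nonzero, then every set of the form $\{h\in\CC:J_{f,g}(h)\le t\}$ is weakly compact in $L^r$.
\end{lemma}

\begin{proof}
The set is convex, and it is closed in $L^r$ by Fatou's lemma. By the Cauchy--Schwarz inequality and (\ref{zyg}), its elements satisfy
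$$
\Big(\int f\Big)^2\le t\int\frac1{\re h}\le\frac{ct}{|h(0)|}.
$$
So $|h(0)|$ is bounded on the set, and by (\ref{zyg}) the set is bounded in $L^r$.
\end{proof}

\section{Maximal operator and entropy}

We first treat $M$, where the role of the entropy is easier to see. Recall the theorem of Coifman and Rochberg \cite{CR}: if $0<Mu<\infty$ a.e. and $0<\delta<1$, then $(Mu)^\delta\in A_1$, with a constant depending only on $n$ and $\delta$. For test densities $a,b$ put
$$
d(a,b)=\sup_u\int_{\R^n}(a-b)\log Mu,
$$
the supremum being over all such $u$. This quantity does not depend on the space.

\begin{theorem}\label{max}
Let $X$ be a BFS over $\R^n$. Then $M$ is bounded on $X$ if and only if there are $0<\delta<1$ and $C$ such that, for all test densities,
\begin{equation}\label{maxcond}
\Phi_X(a)-\Phi_X(b)\le\delta\,d(a,b)+C.
\end{equation}
\end{theorem}

By (\ref{varent}), for $L^{p(\cdot)}_w(\R^n)$ this is a family of linear inequalities in $1/p$ and $\log w$.

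\begin{proof}
Suppose that $M$ is bounded on $X$, and let $0<\|f\|_X\le1$. Rubio de Francia's iteration $v=\sum_{k\ge0}(2\|M\|)^{-k}M^k|f|$ gives $|f|\le v$, $\|v\|_X\le2$ and $Mv\le2\|M\|v$. By the reverse H\"older inequality for $A_1$ weights, there are $\delta\in(0,1)$ and $c$, independent of $f$, such that $u=v^{1/\delta}$ satisfies $v\le(Mu)^\delta\le cv$. Therefore
$$
\int a\log|f|\le\delta\int a\log Mu,\qquad \delta\int b\log Mu\le\Phi_X(b)+\log(2c),
$$
and (\ref{maxcond}) follows.

Conversely, assume (\ref{maxcond}). Write $f_Q$ for the average of $f$ over a cube $Q$. By the Fatou property and $X''=X$, it suffices to bound $m=\int g\,Tf$ uniformly, where $f,g$ is a test pair and $Tf=\sum_jf_{Q_j}\chi_{G_j}$ is a finite sum with $f_{Q_j}>0$ and pairwise disjoint sets $G_j\subset Q_j$. We may assume that $m>0$. Define test densities
$$
b=\frac{g\,Tf}m,\qquad\rho_j=\frac{f\chi_{Q_j}}{\int_{Q_j}f},\qquad a=\sum_j\Big(\int_{G_j}b\Big)\rho_j.
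$$
Let $v=(Mu)^\delta$, where $0<Mu<\infty$ a.e. By Jensen's inequality and the Coifman--Rochberg theorem, for almost every $x\in G_j$,
$$
\int\rho_j\log\frac vf\le\log\frac{v_{Q_j}}{f_{Q_j}}\le\log\frac{c\,v(x)}{Tf(x)},\qquad c=c(n,\delta).
$$
Multiply by $b(x)$, integrate over $G_j$, sum over $j$, and take the supremum over $u$. This gives
$$
\delta\,d(a,b)\le\log c+\int a\log f-\int b\log Tf.
$$
In particular, $d(a,b)$ is finite. By (\ref{loz}),
$$
\int b\log Tf=\log m-\int b\log\frac gb\ge\log m+\Phi_X(b).
$$
Hence $\log m\le\log c+\Phi_X(a)-\Phi_X(b)-\delta\,d(a,b)\le\log c+C$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We work on $\T$, with the notation of Section 2.5. The following key lemma attaches a weight to each pair $f,g$. Its second part will give sufficiency, and its third part will give necessity.

\begin{lemma}\label{key}
Let $0<\beta<\pi/2$, and let $f,g\ge0$ be bounded and nonzero. There is $h\in\CC$ such that $w=\re h$ has the following properties.
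\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The integrals $\int f^2w$ and $\int g^2/w$ have a common value $m\in(0,\infty)$.
\item The densities $a=f^2w/m$ and $b=g^2/(mw)$ satisfy
$$
\int(b-a)\log w\ge\beta\|\tilde a-\tilde b\|_{L^1}-c_\beta,
$$
where $c_\beta$ depends only on $\beta$.
\item There are $\zeta_j\in H^\infty$ with $\zeta_j(0)=0$ such that, a.e. on $\T$,
$$
\re\zeta_j\ge s|\zeta_j|-8f^2\quad\text{and}\quad\frac{g^2}{w^2}\le f^2+\liminf_{j\to\infty}|\zeta_j|.
$$
\end{enumerate}
\end{lemma}

We prove the lemma in Section~5, and first deduce the theorem from it.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Sufficiency and the upper bounds.} Let $\alpha(X)<\beta<\pi/2$. Take a test pair $f,g$, and let $h,w,m,a,b$ be given by Lemma~\ref{key}. By (\ref{zyg}), $a,b\in L^r(A)$ for a good set $A$. Lemma~\ref{ent} therefore gives
\begin{align*}
2\log m+\int(b-a)\log w&=\int a\log\frac{f^2}a+\int b\log\frac{g^2}b\\
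&\le E_X(a)-E_X(b)\le\beta\|\tilde a-\tilde b\|_{L^1}+C.
\end{align*}
Comparing this with Lemma~\ref{key}(ii), we get $2\log m\le C+c_\beta$. Thus $J_{f,g}(h)=2m\le C_0$, with $C_0$ independent of $f$ and $g$.

Now let $f,g$ be any nonzero elements of the unit balls of $X,X'$. Put $f_N=\min(|f|,N)\chi_{A_N}$, and define $g_N$ in the same way. For large $N$ the sets $\{h\in\CC:J_{f_N,g_N}(h)\le C_0\}$ are nonempty, decreasing and, by Lemma~\ref{comp}, weakly compact. Take $h$ in their intersection. By monotone convergence and Lemma~\ref{hs}, the weight $u=|h|$ belongs to $\W$ and satisfies
\begin{equation}\label{weight}
\int\Big(|f|^2u+\frac{|g|^2}u\Big)\le\frac{C_0}{\cos\beta}.
\end{equation}
In particular, $X\subset L^1$.

For measurable $f$ and nonzero $g\in X'$, define
$$
N_g(f)=\inf_{u\in\W}\|f\|_{L^2(u)}\|g\|_{L^2(1/u)}=\frac12\inf_{u\in\W}\int\Big(|f|^2u+\frac{|g|^2}u\Big).
$$
The two expressions agree because $\W$ is a cone. Clearly $N_g$ is homogeneous and monotone in $|f|$. It is also subadditive. Indeed, given $u_1,u_2\in\W$, define $u\in\W$ by $1/u=1/u_1+1/u_2$. Then, pointwise,
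$$
|f_1+f_2|^2u+\frac{|g|^2}u\le\sum_{k=1}^2\Big(|f_k|^2u_k+\frac{|g|^2}{u_k}\Big).
$$

Set $\|f\|_*=\sup\{N_g(f):\|g\|_{X'}=1\}$. We have $\int|fg|\le N_g(f)$, so $\|f\|_*<\infty$ implies that $f\in X$ and $\|f\|_X\le\|f\|_*$. By (\ref{weight}), $\|f\|_*\le c\|f\|_X$. Hence $\|\cdot\|_*$ is an equivalent lattice norm on $X$. By the definition of $\W$,
$$
\|Sf\|_*\le K_\beta\|f\|_*,\qquad\|Pf\|_*\le\frac1{\cos\beta}\|f\|_*.
$$
Thus $S$ is bounded on $X$. Letting $\beta\downarrow\alpha(X)$, we obtain the upper bounds in (\ref{norms}).

\smallskip
\emph{Necessity and the lower bounds.} Suppose that $S$ is bounded on $X$. Let $\|\cdot\|_*$ be any equivalent lattice norm, and let $0<\beta<\pi/2$. We claim that
\begin{equation}\label{claim}
\|S\|_*<K_\beta\quad\text{or}\quad\|P\|_*<\frac1{\cos\beta}\qquad\Longrightarrow\qquad\alpha(X)\le\beta.
\end{equation}
This will finish the proof. Indeed, $K_\beta\to\infty$ as $\beta\to\pi/2$, so (\ref{claim}) gives $\alpha(X)<\pi/2$. It also gives the lower bounds in (\ref{norms}) when $\alpha(X)>0$. When $\alpha(X)=0$ they are trivial, since $S^2=I$ and $P^2=P\ne0$.

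Observe that $L^\infty\subset X$. Indeed, for a good set $A$ of positive measure, $S\chi_A-zS(\bar z\chi_A)$ is the nonzero constant $2\int\chi_A$.

Fix a test pair $f,g$, and take $h,w,m,\zeta_j$ from Lemma~\ref{key}. The constants below do not depend on $f$, $g$ or $j$. We have $\|f\|_*\le c$, and the numbers $B_j=\||\zeta_j|^{1/2}\|_*$ are finite. Let us show that they are bounded. By the inner--outer factorization, $\zeta_j=F_1F_2$ with $F_1,F_2\in H^\infty$, $F_2(0)=0$ and $|F_1|=|F_2|=|\zeta_j|^{1/2}$ on $\T$.

Assume first that $\|S\|_*<K_\beta$. Put $\psi=F_1-\overline{F_2}$, so that $S\psi=F_1+\overline{F_2}$. By Lemma~\ref{key}(iii),
\begin{align*}
|\psi|^2&=2|\zeta_j|-2\re\zeta_j\le2(1-s)|\zeta_j|+16f^2,\\
|S\psi|^2&=2|\zeta_j|+2\re\zeta_j\ge2(1+s)|\zeta_j|-16f^2.
\end{align*}
Consequently,
$$
\sqrt{2(1+s)}\,B_j\le\|S\psi\|_*+4c\le\|S\|_*\big(\sqrt{2(1-s)}\,B_j+4c\big)+4c.
$$
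Since $\|S\|_*\sqrt{1-s}<\sqrt{1+s}$, it follows that $B_j\le C_1$.

Assume next that $\|P\|_*<1/\cos\beta$. This time put $\psi=F_1-s\overline{F_2}$. Then $P\psi=F_1$ and
$$
|\psi|^2=(1+s^2)|\zeta_j|-2s\re\zeta_j\le|\zeta_j|\cos^2\beta+16f^2.
$$
Hence $B_j\le\|P\|_*(B_j\cos\beta+4c)$, and again $B_j\le C_1$.

In both cases, Lemma~\ref{key}(iii) and the Fatou property of the original norm give $\|g/w\|_X\le C_2$. Therefore
$$
m=\int\frac{g^2}w\le\|g\|_{X'}\|g/w\|_X\le C_2.
$$
Let now $a,b$ be arbitrary test densities. By Jensen's inequality and (\ref{pair}),
\begin{align*}
\int a\log\frac{f^2}a+\int b\log\frac{g^2}b
&\le\log\int f^2w+\log\int\frac{g^2}w+\int(b-a)\log w\\
&\le2\log C_2+\beta\|\tilde a-\tilde b\|_{L^1}+\log\frac1{\cos\beta}.
\end{align*}
Take the supremum over test pairs and apply (\ref{diff}). Since $a$ and $b$ can be interchanged, we obtain (\ref{cond}). This proves (\ref{claim}).
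\end{proof}

\section{Proof of Lemma \ref{key}}

By Lemma~\ref{comp}, the functional $J=J_{f,g}$ attains its minimum on $\CC$. Let $h=\exp(\lambda+\tilde v-iv)$ be a minimizer, written as in (\ref{param}). Put
$$
w=\re h,\qquad\phi=f^2-\frac{g^2}{w^2},\qquad y=\widetilde{\phi w}-\phi\im h.
$$
By (\ref{zyg}), $\phi h\in L^r$, and so $y\in L^r$. We begin with the first variation of $J$.

\begin{lemma}\label{euler}
We have $\int\phi w=0$, and $yv=\beta|y|$ a.e.
\end{lemma}

\begin{proof}
Take any $h_1=\exp(\lambda_1+\tilde v_1-iv_1)\in\CC$, and consider the path $h_t=h^{1-t}h_1^t\in\CC$, $0\le t\le1$. The derivative in $t$ of the integrand in $J(h_t)$ is dominated by
$$
c\big(|h|+|h_1|+|h|^{-1}+|h_1|^{-1}\big)\,|\log h_1-\log h|.
$$
This function is integrable, since the first factor is in $L^r$ and the second is in $L^q$ for every $q<\infty$. We may thus differentiate at $t=0$ under the integral sign. By minimality,
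\begin{align*}
0&\le\int\phi\,\Big(w(\lambda_1-\lambda+\tilde v_1-\tilde v)+(v_1-v)\im h\Big)\\
&=(\lambda_1-\lambda)\int\phi w-\int y(v_1-v).
\end{align*}
As $\lambda_1$ is arbitrary, $\int\phi w=0$. Choosing $v_1=\beta\sgn y$, we obtain $\int(\beta|y|-yv)\le0$. The integrand is nonnegative, so it vanishes a.e.
\end{proof}

The second step turns these relations into an analytic function. Let
$$
\Sigma=\{z\in\mathbb C:\re z\ge s|z|\}
$$
be the closed sector $|\arg z|\le\pi/2-\beta$, and put $\kappa=\|f\|_\infty^2$.

\begin{lemma}\label{zeta}
There is an analytic function $\zeta$ in the disc such that $\zeta(0)=0$, $\re\zeta\ge-\kappa$, and its nontangential boundary values satisfy
\begin{equation}\label{bdry}
\zeta+f^2-\frac{g^2}{w^2}\in\Sigma\quad\text{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
The function
$$
G=\phi w+i\,\widetilde{\phi w}=\phi h+iy
$$
belongs to $H^r$, and $G(0)=0$ by Lemma~\ref{euler}. Set $\zeta=-G/h$. On $\T$ we have
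$$
\zeta+\phi=-\frac{iy\,e^{iv}}{|h|}.
$$
By Lemma~\ref{euler}, $v=\beta\sgn y$ where $y\ne0$. So the right-hand side has argument $\beta-\pi/2$ where $y>0$, and $\pi/2-\beta$ where $y<0$. This proves (\ref{bdry}).

It follows that $\zeta+\kappa\in\Sigma$ a.e. on $\T$. Hence the function
$$
F=(\zeta+\kappa)h=\kappa h-G\in H^r
$$
has nonnegative real part on $\T$. Since $\re F(0)=\kappa\re h(0)>0$, we have $\re F>0$ in the disc. Therefore $\arg F-\arg h$ is a harmonic branch of $\arg(\zeta+\kappa)$, bounded in modulus by $\pi/2+\beta<\pi$. As $F\ne0$ a.e. on $\T$, the boundary values of this branch are the principal arguments of nonzero points of $\Sigma$, and so have modulus at most $\pi/2-\beta$. A bounded harmonic function is the Poisson integral of its boundary values. Thus $\zeta+\kappa\in\Sigma$ throughout the disc, and in particular $\re\zeta\ge-\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
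Part (i) is the identity $\int\phi w=0$.

For (ii), note that $\phi w=m(a-b)$. Hence $\tilde a-\tilde b=y/m+e$, where $e=\phi\im h/m$ satisfies
$$
\|e\|_{L^1}\le\tan\beta\,\|a-b\|_{L^1}\le2\tan\beta.
$$
By Lemma~\ref{euler},
$$
\int(\tilde a-\tilde b)v\ge\frac\beta m\|y\|_{L^1}-\beta\|e\|_{L^1}\ge\beta\|\tilde a-\tilde b\|_{L^1}-4\beta\tan\beta.
$$
Now (ii) follows from (\ref{pair}).

For (iii), we truncate the function $\zeta$ of Lemma~\ref{zeta}. Let $0<\varepsilon\le1/(2\kappa)$ and $\tau_\varepsilon(z)=z/(1+\varepsilon z)$. In the half-plane $\re z\ge-\kappa$ we have $|1+\varepsilon z|\ge1/2$, so $\tau_\varepsilon$ is bounded there and $|\tau_\varepsilon'|\le4$. Also, $\tau_\varepsilon(\Sigma)\subset\Sigma$, because $1/\tau_\varepsilon(z)=1/z+\varepsilon$.

Take $\varepsilon_j\to0$ and put $\zeta_j=\tau_{\varepsilon_j}(\zeta)$. Then $\zeta_j\in H^\infty$ and $\zeta_j(0)=0$. By (\ref{bdry}), a.e. on $\T$,
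$$
\tau_{\varepsilon_j}(\zeta+f^2)\in\Sigma\quad\text{and}\quad|\zeta_j-\tau_{\varepsilon_j}(\zeta+f^2)|\le4f^2.
$$
The function $\re z-s|z|$ is $2$-Lipschitz and nonnegative on $\Sigma$. Hence $\re\zeta_j-s|\zeta_j|\ge-8f^2$. Finally, $\zeta_j\to\zeta$ a.e., and taking real parts in (\ref{bdry}) gives $g^2/w^2\le f^2+|\zeta|$.
\end{proof}

\section{Concluding remarks and open questions}

\subsection{The exact range of self-improvement}
For $0<\theta<1$, the norm of the Calder\'on product $Y^\theta Z^{1-\theta}$ is the infimum of $\|f_1\|_Y^\theta\|f_2\|_Z^{1-\theta}$ over all $f_1,f_2$ with $|f|\le|f_1|^\theta|f_2|^{1-\theta}$. Directly from this definition, its entropy is $\theta\Phi_Y+(1-\theta)\Phi_Z$ (cf. \cite{K}). Using (\ref{loz}) and $E_{L^2}=0$, we obtain the following from Theorem~\ref{main}.

\begin{cor}\label{scale}
Let $X,Y$ be BFS over $\R$ with $X=Y^\theta(L^2)^{1-\theta}$. Then $\alpha(X)=\theta\alpha(Y)$. Hence $H$ is bounded on $Y$ if and only if $X$ has an equivalent lattice norm in which $\|H\|<\tan\frac{\pi(1+\theta)}4$.
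\end{cor}

For example, $H$ is bounded on $L^p$ for $1<p<2$ and is unbounded on $L^1$. This forces $\alpha(L^1)=\pi/2$, and then $\alpha(L^p)=\pi|1/p-1/2|$ for all $p$. The numbers in (\ref{norms}) become $\cot\frac\pi{2\max(p,p')}$ and $1/\sin\frac\pi p$. By \cite{P,HV}, these are the norms of $H$ and $P$ for the usual norm of $L^p$. In our argument they come from the range of boundedness alone.

In the variable setting, let $t\in\R$ be such that the exponent defined by $1/q-1/2=t(1/p-1/2)$ satisfies $1<q_-\le q_+<\infty$. Then $E_{q,w^t}=tE_{p,w}$. By Corollary~\ref{var}, each of $M$ and $H$ is bounded on $L^{q(\cdot)}_{w^t}(\R)$ if and only if
$$
|t|\,\alpha\big(L^{p(\cdot)}_w\big)<\frac\pi2.
$$
In particular, if $H$ has norm $K$ on $L^{p(\cdot)}_w$, this holds whenever $|t|(4\arctan K-\pi)<\pi$. The value $t=-1$ gives the associate space considered in \cite{D,L1}.

\subsection{Change of weight}
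Let $X_w$ be the BFS with norm $\|fw\|_X$. The angle also measures exactly how large a weight the space $X$ can absorb.

\begin{cor}\label{pert}
Let $H$ be bounded on $X$, and let $\gamma\ge0$. Then $H$ is bounded on $X_w$ for every $w=e^{\tilde v/2}$ with $v$ real and $\|v\|_\infty\le\gamma$ if and only if $\alpha(X)+\gamma<\pi/2$.
\end{cor}

\begin{proof}
Pass to $\T$. For densities $a,b$ which are test densities for both spaces,
\begin{equation}\label{shift}
E_{X_w}(a)-E_{X_w}(b)=E_X(a)-E_X(b)+\int(\tilde a-\tilde b)v.
\end{equation}
Hence $\alpha(X_w)\le\alpha(X)+\gamma$, which proves sufficiency.

For necessity, recall from Section~4 that $L^\infty\subset X\subset L^1$, so every bounded density is a test density. The quantity $L=\|\tilde a-\tilde b\|_{L^1}$ takes arbitrarily large values. Since $\alpha(X)<\infty$, the difference $E_X(a)-E_X(b)$ stays bounded when $L$ does. Hence there are test densities $a_j,b_j$ such that
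$$
L_j=\|\tilde a_j-\tilde b_j\|_{L^1}\to\infty,\qquad\frac{E_X(a_j)-E_X(b_j)}{L_j}\to\alpha(X).
$$

The functions $y_j=(\tilde a_j-\tilde b_j)/L_j$ have norm one in $L^1$, and they tend to zero in measure by Kolmogorov's weak type inequality. So there are sets $D_j$ with $|D_j|\to0$ and $\int_{D_j}|y_j|\to1$. Passing to a sparse subsequence and removing from each $D_j$ all the later sets, we may assume that the $D_j$ are pairwise disjoint. Put $v=\gamma\sgn y_j$ on $D_j$, and $v=0$ elsewhere. Then $\int y_jv\to\gamma$.

If $S$ is bounded on the corresponding space $X_w$, then $a_j,b_j$ are test densities for $X_w$ as well. By (\ref{shift}) and Theorem~\ref{main}, $\alpha(X)+\gamma\le\alpha(X_w)<\pi/2$.
\end{proof}

\subsection{Two questions}
Our proof produces almost optimal norms, and their distance from the original norm may grow as $\beta\downarrow\alpha(X)$.

\begin{que}
For which spaces are the infima in (\ref{norms}) attained?
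\end{que}

Theorem~\ref{max} holds in every dimension, but Theorem~\ref{main} depends on analytic functions.

\begin{que}
Is there an analogue of (\ref{norms}) for the Riesz transforms in $\R^n$, $n\ge2$?
\end{que}

\begin{thebibliography}{99}

\bibitem{CR}
R.R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. \textbf{79} (1980), 249--254.

\bibitem{CS}
M. Cotlar and C. Sadosky, \emph{On some $L^p$ versions of the Helson--Szeg\H{o} theorem}, Conference on harmonic analysis in honor of Antoni Zygmund, Wadsworth, 1983, 306--317.

\bibitem{D}
L. Diening, \emph{Maximal function on Musielak--Orlicz spaces and generalized Lebesgue spaces}, Bull. Sci. Math. \textbf{129} (2005), 657--700.

\bibitem{Ga}
J.B. Garnett, \emph{Bounded analytic functions}, Academic Press, 1981.

\bibitem{Gi}
T.A. Gillespie, \emph{Factorization in Banach function spaces}, Indag. Math. \textbf{43} (1981), 287--300.

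\bibitem{GOR}
F. Gon\c{c}alves, T. Oikari and T. Roberts, \emph{An $A_1$ characterization of the boundedness of the maximal function on weighted variable Lebesgue spaces}, arXiv:2611.33058.

\bibitem{HS}
H. Helson and G. Szeg\H{o}, \emph{A problem in prediction theory}, Ann. Mat. Pura Appl. \textbf{51} (1960), 107--138.

\bibitem{HV}
B. Hollenbeck and I.E. Verbitsky, \emph{Best constants for the Riesz projection}, J. Funct. Anal. \textbf{175} (2000), 370--392.

\bibitem{K}
N.J. Kalton, \emph{Differentials of complex interpolation processes for K\"othe function spaces}, Trans. Amer. Math. Soc. \textbf{333} (1992), 479--529.

\bibitem{L1}
A.K. Lerner, \emph{On a dual property of the maximal operator on weighted variable $L^p$ spaces}, arXiv:1509.07664.

\bibitem{L2}
A.K. Lerner, \emph{Dual boundedness of the maximal operator on concave Banach function spaces}, arXiv:2608.01140.

\bibitem{LN}
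E. Lorist and Z. Nieraeth, \emph{Banach function spaces done right}, Indag. Math. \textbf{35} (2024), 247--268.

\bibitem{Lo}
G.Ya. Lozanovski\u{\i}, \emph{On some Banach lattices}, Siberian Math. J. \textbf{10} (1969), 419--431.

\bibitem{N}
Z. Nieraeth, \emph{The Muckenhoupt condition}, arXiv:2405.20907.

\bibitem{P}
S.K. Pichorides, \emph{On the best values of the constants in the theorems of M.~Riesz, Zygmund and Kolmogorov}, Studia Math. \textbf{44} (1972), 165--179.

\bibitem{R}
J.L. Rubio de Francia, \emph{Linear operators in Banach lattices and weighted $L^2$ inequalities}, Math. Nachr. \textbf{133} (1987), 197--209.

\bibitem{Ru}
D.V. Rutsky, \emph{$A_1$-regularity and boundedness of Riesz transforms in Banach lattices of measurable functions}, J. Math. Sci. \textbf{229} (2018), 561--567.

\end{thebibliography}

\end{document}
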